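# The minimum number of 3-colourings of a triangle-free planar graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every triangle-free planar graph on $n$ vertices has at least $2^{cn^{\gamma}}$ proper 3-colourings, where $\gamma=\log_{9/2}3=0.7304\ldots$ and $c>0$ is absolute. This is best possible up to the value of $c$, and it proves a conjecture of Dvořák and Postle. The best previous exponent was $1/2$.

## 1. Introduction

By Grötzsch's theorem, triangle-free planar graphs are 3-colourable. Thomassen [11] conjectured that they have exponentially many 3-colourings, and proved the lower bound $2^{n^{1/12}/20000}$. Asadi, Dvořák, Postle and Thomas [1] improved this to $2^{\sqrt{n/212}}$, which is the best bound we know of.

Thomassen [12] later disproved his conjecture. Dvořák and Postle [7] then constructed, for infinitely many $n$, examples with at most $64^{n^\gamma}$ colourings. They conjectured that the exponent $\gamma=\log_{9/2}3$ is optimal [7, Conjecture 1]. We prove this.

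**Theorem 1.** There is $c>0$ such that every triangle-free planar graph on $n$ vertices has at least $2^{cn^\gamma}$ proper 3-colourings.

Put $\alpha=1-\log_32=0.369\ldots$, so that $\gamma=1/(1+\alpha)$. A *diagonal* of a 4-cycle is a pair of opposite vertices. A colouring *splits* a diagonal if it gives its ends different colours. A *4-face* is a face that is the whole inside of a 4-cycle. The main step is the following.

**Theorem 2.** There is $\varepsilon>0$ with the following property. For any $k\ge1$ marked 4-faces of a triangle-free plane graph, there is a random 3-colouring that splits each diagonal of each marked face with probability at least $\varepsilon k^{-\alpha}$.

Dvořák and Sereni [8] showed that Thomassen's conjecture is equivalent to a linear bound in the next statement. We obtain the true order of growth.

**Corollary 3.** If deleting $k$ edges makes a planar graph triangle-free, then at least $\varepsilon k^{\log_32}$ of them can be put back so that the graph is 3-colourable.

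*Proof.* Replace each deleted edge $uv$ by a new 4-face $uaxc$ and an edge $xv$. If $ac$ is split, then $x$ has the colour of $u$, so $u$ and $v$ differ. Apply Theorem 2. ∎

This is sharp, because the construction in [7] has $3^\ell$ "leaf pairs" of which at most $2^\ell$ can be split at once.

**Method and credit.** We use the central idea of the work of Dvořák, Král' and Thomas on quadrangulations [4]: pass to a subgraph in which almost all faces have length four, and control its colourings by winding numbers and edge-disjoint paths in the dual. We also borrow laminar families of 5-cycles from [1], requests from [8], quadrangulated annuli around local constraints from [3], and the idea of scattering constraints by deleting few vertices from [6].

Section 3 derives Theorem 1 from Theorem 2. Section 4 derives Theorem 2 from a proposition that is proved in Section 5.

## 2. Tools

Colourings are proper and take values in $\mathbb Z_3$. For an edge $xy$, let $\delta_\varphi(x,y)\in\{1,-1\}$ be congruent to $\varphi(y)-\varphi(x)$. Extend $\delta$ additively to walks. Then $\delta=0$ on closed walks of length 2 or 4, and $\delta=\pm3$ on 5-cycles. So exactly one edge of a coloured 5-cycle, its *minority edge*, has sign opposite to the others.

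For a cycle $Z$ in a plane graph $G$, let $G[Z]$ be the subgraph drawn in the closed disc bounded by $Z$. A *request* is a 4-face together with one of its diagonals. It is *satisfied* if that diagonal is split. A colouring splits at most one diagonal of any 4-cycle.

We use five published results.

**Fact A** (Grötzsch; Gimbel and Thomassen [9]). Let $G$ be a triangle-free plane graph with outer cycle $C$. If $|C|\le5$, every colouring of $C$ extends to $G$. If $|C|=6$ and $C$ has no chord, every colouring with $\delta(C)=0$ extends.

**Fact B** (a special case of [4, Lemma 5.2]). Let $G$ be triangle-free and drawn in the sphere with $h\ge1$ holes, each bounded by a 5-cycle of $G$. Suppose all 4-cycles are contractible. Then $G$ has a subgraph $H$ containing these 5-cycles such that every colouring of $H$ extends to $G$, and the faces of $H$ other than open discs of length four have total length $O(h)$.

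The next fact needs some definitions. Let $TW_1=K_4$. Obtain $TW_{n+1}$ from $TW_n$ by deleting an edge $uv$ that lies in two triangles, and adding vertices $a,c,x$ and edges $ua,uc,xa,xc,ac,xv$. Each $TW_n$ has two disjoint *end edges*, each lying in two triangles.

A *Havel–Thomas–Walls graph* arises as follows. One end edge is deleted. Its ends form the *interface pair*, and they are opposite on the outer 4-cycle. The other end edge is either kept or replaced by Havel's quasi-edge, a fixed graph with two disjoint triangles (see [2]).

A *patch* is a quadrangulated disc bounded by a chordless hexagon. *Patching* replaces each vertex in an independent set of degree-three vertices by a patch, whose boundary alternates between the three old neighbours and three new vertices. *Framing* adds up to two common neighbours of the interface pair, to form a new outer 4-cycle.

**Fact C** (Dvořák and Lidický [5]). Suppose a plane graph has at most two triangles, and some colouring of its outer 4-cycle $Z$ does not extend. Then it has a subgraph with outer cycle $Z$ that is either a framed patched Havel–Thomas–Walls graph or a "tent". A tent contains two edge-disjoint triangles.

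**Fact D** (see [10]). For every $r$ there is $\omega$ such that every planar graph has a vertex order with $|W(y)|\le\omega$ for all $y$. Here $W(y)$ is the set of vertices $z$ such that $z$ is the least vertex of some $y$–$z$ path of length at most $r$.

**Fact E** ([1, Lemma 2.1]). Let $G$ be a triangle-free plane graph. Let $G_v$ be obtained by deleting $v$ and identifying all its neighbours. Either $G_v$ is triangle-free for some $v$ of degree at most 7, or some laminar family of 5-cycles covers all vertices of degree at most 7.

Call a vertex of $H\subseteq G$ *regular* if every face of $H$ incident with it is a face of $G$ bounded by a 4-cycle.

**Lemma 4.** Let $G$ be a triangle-free plane graph in which every 4-cycle bounds a face, and let $\emptyset\ne Y\subseteq V(G)$. Then $G$ has an induced subgraph $H$ containing $Y$, with $O(|Y|)$ irregular vertices, such that every colouring of $H$ extends to $G$.

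*Proof.* Delete one edge at each non-isolated vertex of $Y$. Let $Y'$ consist of $Y$ and the ends of the deleted edges. At each $y\in Y'$ attach a new 5-cycle, drawn where a deleted edge left $y$ (anywhere, if $y$ is isolated), and cut out its interior. Every remaining 4-cycle still bounds a face without a hole.

Let $H'$ be given by Fact B, with isolated vertices removed. Let $H$ be induced by $V(H')\cap V(G)$. A colouring of $H$ extends to the new cycles, and hence to $G$. Suppose a vertex outside $Y'$ is incident in $H'$ only with discs of length four. Then it is regular, because the other side of each such 4-cycle contains the holes. ∎

A request with face $F$ is *free* in $G$ if the following holds: for every 4-cycle $Z\ne\partial F$ with $F$ inside it, every colouring of $Z$ extends to a colouring of $G[Z]$ that satisfies the request.

**Lemma 5.** Let $(F,ac)$ be a request that is not free in a triangle-free plane graph. Suppose $a$ and $c$ have only two common neighbours. Then we can write $\partial F=uaxc$ and find a 4-cycle $Z'=uwvw'\ne\partial F$, with $F$ inside it, such that one of the following holds.

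- **(0)** $x=v$.
- **(1)** Each of $a,c$ is the second vertex of a $u$–$v$ path of length three inside $Z'$.
- **(2)** There is a path $wsxs'w'$ inside $Z'$, avoiding $u$, such that $wsxs'w'v$ bounds a patch.

*Proof.* Let $Z$ witness that the request is not free, and apply Fact C to $G[Z]+ac$. The two triangles of this graph share the edge $ac$. This excludes tents, the quasi-edge, and patching an end of the kept end edge, since each of these gives two edge-disjoint triangles. So the kept end edge is $ac$.

For $TW_1$ we get (0), with $Z'=Z$. For $TW_n$ with $n\ge2$, the unpatched graph has the cycle $uaxc$ and an edge $xv$ inside a 4-cycle $uwvw'$, and $u$ has degree four. Patching a vertex of a 4-cycle replaces it, on that cycle, by a vertex of the hexagon. If $v$ is not patched we get (1), whether or not $x$ is patched. If $v$ is patched we get (2). ∎

## 3. Nested 5-cycles and Theorem 1

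Let $N'$ be a 5-cycle in the closed disc of a 5-cycle $N$, in a loopless triangle-free plane multigraph. Suppose all faces between them have length 2 or 4. We adapt the proof of [4, Lemma 2.1].

Take the dual of the graph drawn between $N$ and $N'$. Call the outside of $N$ the *source* and the inside of $N'$ the *sink*. Every cycle separating them is odd, so it has length at least five. By Menger's theorem the dual has five edge-disjoint source–sink paths. Call them *tracks*, and choose them of minimum total length.

The remaining dual edges decompose into *spare cycles*. Direct the tracks towards the sink, and direct each spare cycle cyclically. Call this orientation $\mathcal O$. By minimality, the union of the tracks has no directed cycle.

A colouring with $\delta(N)=3$ also orients the dual, according to the signs $\delta$. This orientation is balanced at every face between the cycles, and it has net outflow 3 at the source. Conversely, every such orientation comes from a colouring, which is unique up to adding a constant.

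The edges on which such an orientation differs from $\mathcal O$ form a *unit flow*: an edge-disjoint union of one directed source–sink path and some directed cycles of $\mathcal O$. So these colourings, up to constants, correspond bijectively to unit flows. The first and last edges of the path are dual to the minority edges of $N$ and $N'$. The case $\delta(N)=-3$ follows by negating colours.

**Lemma 6.** Suppose $N\cap N'$ is empty, a vertex, or an edge. Suppose also that every $N$–$N'$ path avoiding $N\cap N'$ has length at least five. Then any edges $e\in E(N)\setminus E(N')$ and $e'\in E(N')\setminus E(N)$ are the minority edges of some colouring of the region.

*Proof.* Suppose $e'$ is not reachable from $e$ in $\mathcal O$. Let $U$ be the set of faces between the cycles that are reachable from $e$. All edges leaving $U$ go to the sink. Their number $r$ is at most 4, and at most 3 if the cycles share an edge. Exactly $r$ edges enter $U$, and $e$ is one of them.

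The track ending in $e'$ avoids $U$. So the source and sink lie in one component of the dual minus $U$. The edges between that component and $U$ are dual to a cycle $K$. This cycle consists of the $r$ leaving edges, which lie on $N'$, and at most $r$ entering edges, including $e$.

Let $K'$ be the subpath of $K$ through $e$ that meets $N'$ exactly in its ends. It has length at most $r$. By the distance hypothesis, both its ends lie in $N\cap N'$. So they are the ends of a common edge $zz'$, and $r\le3$. As there are no triangles, $|K'|=r=3$. Then the rest of $K$ is a $z$–$z'$ path of length three in $N'$, which is impossible. ∎

**Lemma 7.** Let $N_0,\dots,N_r$ be distinct nested 5-cycles in a triangle-free plane graph, with only 4-faces between $N_0$ and $N_r$. There is a set of at most one request in this region with the following property. For every colouring that satisfies it, the values of $\delta$ on $N_0\cup N_r$ extend in at least $2^{r/231-2}$ ways to the values of $\delta$ for a colouring of the region.

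*Proof.* Construct $\mathcal O$ for $N_0$ and $N_r$. Track $j$ crosses each $N_i$ exactly once, in an edge $e_{ij}$, and no spare cycle crosses $N_i$.

Let $R_{ij}$ be the set of edges of $N_r$ reachable from $e_{ij}$. These sets are nonempty and they shrink as $i$ grows, so they change at most 20 times in all. Choose an interval $[i_0,i_1]$ with $i_1-i_0\ge r/21-1$ on which all five sets are constant.

Each *gap* between consecutive cycles contains a face. So either the gap contains a spare cycle, or it contains no spare cycle and has a face lying on two tracks. There are ten pairs of tracks. One of these eleven possibilities occurs in $h\ge(i_1-i_0)/11$ gaps of the interval. We may assume $h\ge1$.

Suppose $h$ gaps contain spare cycles. Then no request is needed. Given a unit flow, follow its path to some $e_{i_0j}$. Follow track $j$ to $e_{i_1j}$, and continue to the original last edge, using $R_{i_0j}=R_{i_1j}$. Adding any subset of the $h$ spare cycles gives $2^h$ unit flows.

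Otherwise tracks $j$ and $j'$ meet in faces $f_1,\dots,f_h$, in this order, which lie in distinct gaps without spare cycles. The orientation $\mathcal O$ at $f_1$ corresponds to a colouring of $\partial f_1$. Request a diagonal that this colouring does not split.

The unit flow of any colouring satisfying the request passes through $f_1$. The gap of $f_1$ has no directed cycle, so the path of the flow passes through $f_1$. Its last edge therefore lies in $R_{i_0j}=R_{i_1j}$. Follow this path to $f_1$. From each $f_t$ to $f_{t+1}$ use either track. Then follow track $j$ to $e_{i_1j}$ and continue to the original last edge. This gives $2^{h-1}$ unit flows. ∎

**Proof of Theorem 1 from Theorem 2.** We use induction on $n$, with $c\le1/7$ sufficiently small. We may assume $G$ is connected, since $n^\gamma$ is subadditive.

Suppose $G_v$ is triangle-free for some $v$ of degree at most 7. Then $G_v$ has at least $n-7$ vertices, and $G$ has at least twice as many colourings as $G_v$, so induction applies. Otherwise Fact E gives a laminar family of at least $n/10$ five-cycles, because at least half the vertices have degree at most 7.

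Let $G$ have $2^L$ colourings. In any colouring, the three bichromatic subgraphs have at least $2n-|E(G)|$ components in total. Swapping colours on components gives $2n-|E(G)|\le3L$; this is Thomassen's argument [11]. By Euler's formula, at most $6L$ faces have length other than four.

Classify the 5-cycles of the family by the set of such faces inside them. These sets are nonempty and laminar, so there are at most $12L$ classes. Each class is a chain as in Lemma 7, and the regions of different chains share no face. The chain lengths $r_i$ sum to at least $n/10-12L$.

Apply Theorem 2 to the requests from Lemma 7. Some colouring satisfies the requests of chains whose total length is at least $\varepsilon(12L)^{-\alpha}(n/10-12L)$. The changes of $\delta$ in different regions can be made independently, since every face sum remains divisible by three. Hence
$$L\ \ge\ \frac{\varepsilon}{231}(12L)^{-\alpha}\Bigl(\frac n{10}-12L\Bigr)-24L .$$
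It follows that $L^{1+\alpha}=\Omega(n)$, with a constant independent of $c$. ∎

## 4. Proof of Theorem 2

Free requests can be satisfied with a loss smaller than $k^{\alpha}$.

**Proposition 8.** There is a constant $A$ with the following property. Let $G$ be a triangle-free plane graph with outer 4-cycle $Z\neq G$, and let $\tau$ be a colouring of $Z$. Given at most $k$ free requests in distinct faces, some random extension of $\tau$ satisfies each of them with probability at least $1/(Ak^{1/4})$.

We prove this in Section 5 and assume it here.

For a 4-cycle or 4-face $Z$, let $k(Z)$ be the number of marked faces inside it. Put $f(Z)=\varepsilon(k(Z)/k)^\alpha$, where $\varepsilon$ is a small constant. A random colouring of $Z$ is *admissible* if:

- **(A1)** each diagonal is split with probability at least $f(Z)$; and
- **(A2)** each diagonal whose ends have a common neighbour strictly inside $Z$ is unsplit with probability at least $2f(Z)$.

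**Claim.** Every admissible random colouring of $Z$ extends to a random colouring of $G[Z]$ that splits each diagonal of each marked face inside $Z$ with probability at least $\varepsilon k^{-\alpha}$.

Theorem 2 follows by surrounding $G$ with a new, uniformly coloured 4-cycle.

We prove the claim by induction on the number of vertices inside $Z$. It is immediate if there are none. It follows from Fact A if $k(Z)=0$.

Otherwise we find a subgraph $G_1\supseteq Z$ and some 4-faces of $G_1$, called *cells*, which contain all marked faces and the rest of $G[Z]$. We extend the random colouring to $G_1$ so that it is admissible on every cell. The induction hypothesis, applied in each cell, then finishes the proof.

### 4.1 A diagonal of $Z$ has an inner common neighbour

Let $Z=uwvw'$. Let $w=x_0,\dots,x_t=w'$, with $t\ge2$, be the common neighbours of $u$ and $v$ in $G[Z]$, in order. The cells are $ux_{i-1}vx_i$. Colour the inner vertices $x_i$ independently and uniformly from their available colours.

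The probability that $x_{i-1}x_i$ is split is half the probability that $uv$ is unsplit. So it lies in $[f(Z),1/2]$. The diagonal $uv$ satisfies (A1), and (A2) is vacuous for it in each cell. So the colouring is admissible on every cell.

### 4.2 No diagonal of $Z$ has an inner common neighbour

The *children* are the 4-cycles of $G[Z]$, other than $Z$, with maximal interiors. Their interiors are disjoint. Indeed, two crossing 4-cycles form a $K_{2,4}$, whose outer cycle is larger than both and is not $Z$.

Delete the interiors of the children to obtain $G_0$. Every 4-cycle of $G_0$ bounds a face, and $G_0$ contains no $K_{2,3}$.

By Lemma 5, a request of $G_0$ that is not free satisfies (1) or (2) with $Z'=Z$. If a child $F=uaxc$ satisfies (1) or (2), call it *bound* to the diagonal $uv$, with *apex* $u$. As there are no triangles, $a,x,c\notin Z$. So the request $(F,ux)$ is free. There are three kinds of bound children:

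- kind I: (1) holds and $x$ is adjacent to $v$;
- kind II: (1) holds and $x$ is not adjacent to $v$;
- kind III: (2) holds.

**A child of kind III is the only child bound to its diagonal.** Let $\Pi$ be its patch and let $Q=wsxs'w'$. The patch is bipartite, and it is all of $G_0$ in its hexagon. None of $s,x,s'$ is adjacent to $u$ or $v$. So no $u$–$v$ path has length three, which excludes kinds I and II.

Suppose another child of kind III has $x'$ and $Q'$ in place of $x$ and $Q$. Note that $x'$ is adjacent to neither $w$ nor $w'$.

If its apex is $v$, then $x'$ is an inner vertex of $\Pi$, in the bipartition class of $v$. The common neighbour $t$ of $x'$ and $w$ on $Q'$ then lies in $\Pi$, in the class of $w$. So the edge $tw$ is not in $\Pi$, which forces $t\in\{x,w'\}$. Neither vertex is adjacent to $w$, a contradiction.

If its apex is $u$, then $x'\ne x$, as there is no $K_{2,3}$. Also $x'\notin\Pi$: it is not on the hexagon, and it is joined to $u$ by a two-edge path avoiding $w,w'$. Hence $Q'$ lies on the closed $u$-side of $Q$, so $x$ lies in the second patch. By symmetry $x$ lies outside that patch, a contradiction.

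**The cells.** Obtain $G_1$ from $G_0$ by restoring, in each child $uaxc$ of kind I or III, all common neighbours of $u$ and $x$ with their edges to $u$ and $x$. The cells are the faces into which these children are cut, together with all other children.

**Paths of length three.** The paths $uabv$ in $G_1$ do not cross, since two of them can share only a first or a last edge. Order them as $P_0,\dots,P_t$ from $w$ to $w'$. They cut the disc into two pentagons and regions between consecutive paths. Each such region is bounded by a 4-cycle, or by a hexagon with no chord inside.

By Fact A, a colouring of $Z\cup P_0\cup\dots\cup P_t$ extends to $G_1$ whenever all $\delta(P_i)$ are equal. A cell in a child of kind I or II bound to $uv$ occupies the corner at $u$ or at $v$ of one of the regions between consecutive paths.

We now describe two ways to extend a colouring of $Z$.

**The special extension.** Suppose $uv$ is split. We construct a random extension with this property: in every cell $F'$ inside a child bound to $uv$, the diagonal avoiding the apex is split with probability at least $(k(F')/k(Z))^\alpha$. Call this number the *demand* of $F'$.

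For kind III, colour $x$ like $u$, and colour $s,s'$ like $v$. Colour the common neighbours of $u$ and $x$ alternately with the other two colours. The rest consists of two pentagons and the patch, so Fact A applies.

For kinds I and II, assume $u$ has colour 0 and $v$ has colour 1. A path $uabv$ has three *states*:
$$(\varphi(a),\varphi(b))=(2,0),\quad(1,0),\quad(1,2).$$
Each has $\delta=1$. Start with any state on $P_0$. On passing from $P_{i-1}$ to $P_i$, exchange the first two states if the vertex $a$ changes. Then exchange the last two states if the vertex $b$ changes.

The three starting states give three colourings $\varphi_1,\varphi_2,\varphi_3$. Each relevant diagonal is unsplit in exactly one of them. Let $y_j$ be the largest demand of a cell that fails in $\varphi_j$, or 0 if there is none. These are demands of distinct cells, so concavity gives
$$y_1+y_2+y_3\le3^{1-\alpha}=2 .$$
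We can therefore choose each $\varphi_j$ with probability at most $1-y_j$. This meets every demand.

**The ordinary extension.** For any colouring of $Z$, we construct a random extension such that:

- each free request on a child $F$ is satisfied with probability at least $4f(F)$; and
- in each child $uaxc$ of kind II, the diagonal $ux$ is unsplit with probability at least $1/8$.

With probability $1/2$, proceed as follows. For $j\ge0$, fewer than $2^{j+1}$ children satisfy $2^{-j-1}<k(F)/k(Z)\le2^{-j}$. Their free requests form two sets, each in distinct faces. Choose $j$ with probability proportional to $2^{(1/4-\alpha)j}$. Choose one of the two sets at random, and apply Proposition 8 in $G_0$. Each of these requests is satisfied with probability $\Omega(2^{-\alpha j})$, which suffices when $\varepsilon$ is small. Extend to $G_1$ arbitrarily.

Otherwise choose $u\in V(Z)$ uniformly, and let $v$ be the opposite vertex. Colour all paths $P_i$ identically. A child $uaxc$ of kind II lies in a hexagonal region $uabvb'c$. Give $x$ the colour of $u$. The hexagon $xabvb'c$ has $\delta=0$ and no chord inside, so Fact A completes the colouring.

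**Combining the extensions.** By (A1), for each diagonal of $Z$ we can choose an event of probability exactly $f(Z)$ on which it is split. The two events are disjoint. On each, use the corresponding special extension. With the remaining probability, which is at least $1/2$, use the ordinary extension.

In an unbound child $F$, each diagonal is split with probability at least $2f(F)$. Hence each is also unsplit with at least that probability.

Now let $F'=ua'xc'$ be a cell in a bound child.

- The special extension splits $a'c'$ with probability at least $f(Z)(k(F')/k(Z))^\alpha=f(F')$.
- The ordinary extension splits $ux$, and so leaves $a'c'$ unsplit, with probability at least $2f(F')$.
- Condition (A2) for $ux$ is vacuous for kinds I and III. For kind II it holds because $1/16\ge2\varepsilon$.

So the colouring is admissible on every cell. ∎

## 5. Proof of Proposition 8

The *cost* of a set of requests is the least $M$ such that some random extension of $\tau$ satisfies each of them with probability at least $1/M$. Cost is subadditive, by mixing distributions. Let $M(k)$ be the supremum of the costs in Proposition 8. Freeness gives $M(k)\le k$.

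If a 4-cycle other than $Z$ has a vertex inside it, we can colour its outside first and then its inside. Freeness is inherited by both parts. So it suffices to consider graphs in which **every 4-cycle bounds a face**.

Let $R$ be a large absolute constant, fixed in §5.3. Let $\omega$ be given by Fact D for $r=2R$. Let $K_0$ be large and let $K_{j+1}=K_j^{12}$. Implicit constants will not depend on $K_0$. We prove that, for $k\ge K_{\omega+1}$,
$$M(k)\le\sum_{j=0}^{\omega}CK_j^2\,M\bigl(Ck/K_j^{12}\bigr),\tag{$*$}$$
where $C$ is absolute. Choose $K_0$ so that $C^{5/4}\sum_jK_j^{-1}\le1$. Then $M(k)=O(k^{1/4})$ follows by induction.

### 5.1 Scattering the requests

In the face $F_q$ of each request $q$, put an *anchor* $p_q$ adjacent to its four vertices. Put a similar vertex $p_0$ in the outer face. Add edges to obtain a plane triangulation $T$, and order it as in Fact D.

Let $\mu(y)$ count the requests $q$ with $y\in W(p_q)$. For each $q$ there is $j\in\{0,\dots,\omega\}$ such that no $y\in W(p_q)$ has $K_j<\mu(y)\le K_{j+1}$. Fix $j$ and consider the requests assigned to it.

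Let $X$ consist of $p_0$ and all $y$ with $\mu(y)>K_{j+1}$, together with the four neighbours of each added vertex among them. Then $V(Z)\subseteq X$ and $|X|=O(k/K_{j+1})$.

Two requests *conflict* if their sets $W(p_q)$ meet outside $X$. Each request has at most $\omega K_j$ conflicts. So the requests fall into $O(K_j)$ conflict-free families. To prove $(*)$, it suffices to show that each family has cost
$$O(\log K_{j+1})\cdot M\bigl(O(k/K_{j+1})\bigr).$$
In particular, we may *set aside* $O(|X|)$ requests at any of $O(\log K_{j+1})$ stages.

Fix a family, and set aside the requests whose anchors are in $X$. Let $B_q$ be the ball of radius $R$ about $p_q$ in $T-X$. The *level* of a vertex of $B_q$ is its distance from $p_q$ in $T-X$. The balls are disjoint, since the least vertex of a short path between two anchors would give a conflict.

The *hubs* of $q$ are the vertices of $X$ adjacent to $B_q$. They are vertices of $G$. Contracting the balls and using planarity shows two things. At most $2|X|$ requests have three or more hubs; set them aside. At most $3|X|$ pairs occur as the set of hubs of a request.

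A *local path* of $q$ is a path of $G$ between its two hubs whose interior is nonempty and lies in $B_q$. Two vertices of $G$ have at most three common neighbours. So $O(|X|)$ requests have a local path of length two; set them aside.

Requests with a local path of length three are treated in §5.6. Call all other remaining requests *remote*.

### 5.2 Remote requests stay free

**Lemma 9.** Let $q$ be remote. Let $J$ be a triangle-free plane graph with $F_q$ as a face. Suppose that each edge of $J$ that has an end of level at most 10, or that joins the hubs of $q$, is an edge of $G$ drawn as in $G$. Then $q$ is free in $J$.

*Proof.* Let $q=(F,ac)$. Each vertex of $F$ is a hub or has level 1. No two opposite vertices of $F$ are both hubs. A third common neighbour of $a$ and $c$ in $J$ would be one in $G$. That would force $G=K_{2,3}$ and give $q$ three hubs. So if $q$ is not free, Lemma 5 gives a cycle $Z'=uwvw'$.

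Suppose $Z'$ has a vertex of level at most 5. There is no local path of length two, so every vertex of $Z'$ is a hub or has level at most 7. Then $Z'$ is a 4-cycle of $G$ that encloses $F$ and differs from both $Z$ and $\partial F$. This is impossible.

Hence $Z'$ has no vertex of level at most 5. In particular $u$ is a hub, and $x$ has level 1. This excludes (0).

In case (1), we may assume $a$ is not a hub. On the path $uayv$, the vertex $y$ is not a hub, since there is no local path of length two. So $v$ is a hub, and this is a local path of length three.

In case (2), one of the paths $xsw$ and $xs'w'$ has no hub. So $w$ or $w'$ has level at most 3.

Both are contradictions. ∎

### 5.3 Quadrangulated zones

Let $Q'$ be any set of remote requests in the family. In §§5.3–5.6 we find a subset of at least half of $Q'$ with cost $O(1)\cdot M(O(|X|))$. After $\lceil\log_2K_{j+1}\rceil$ repetitions, at most $k/K_{j+1}$ requests remain. This gives the required bound.

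For $1\le i\le R$, the hubs and the vertices of level $i$ separate $p_q$ from $p_0$. A minimal separating subset is the vertex set of an induced cycle $C_i^q$ of the triangulation $T$. Let $D_i^q$ be its open disc, which contains $p_q$. Then $D_i^q\subset D_{i+1}^q$.

Any other ball $B_{q'}$ lies on one side of $C_i^q$. As $C_i^q$ is induced, the cycles of $q'$ lie in the closure of that side. So all these discs form a laminar family.

Let $Y$ consist of $V(Z)$ and, for each $q\in Q'$, the hubs of $q$ and the vertices of $F_q$. Let $H$ be given by Lemma 4. It suffices to colour $H$.

Let $S$ consist of $Y$, the anchors of $Q'$, and the irregular vertices of $H$. Then $|S|\le\kappa|Q'|$, where $\kappa$ is absolute and does not depend on $R$.

The sets $S\cap D_i^q$ are laminar, so they take at most $2|S|$ values. Different requests give different values, since otherwise each of the two discs would contain the other request's whole ball. So at least half the requests give at most $4\kappa$ values each. Keep these requests.

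If $R$ is large enough in terms of $\kappa$, each kept request has an index $i$ such that:

- $S\cap D_i^q=S\cap D_{i+101}^q$; and
- the cycles $C_i^q,\dots,C_{i+101}^q$ all contain the same hubs.

Call these hubs the *poles* of $q$. We now drop the superscript $q$.

If there is at most one pole, let the *zone* be $\Omega=\overline{D_{i+100}}\setminus D_i$. It is an annulus, pinched at the pole if there is one. If there are two poles $z,z'$, let $\Omega$ be one of the closed discs between a $z$–$z'$ arc of $C_i$ and a $z$–$z'$ arc of $C_{i+100}$. As the cycles are induced, $\Omega$ contains no edge $zz'$.

The zone contains no vertex of $S$ except the poles. In particular it avoids the other balls of $Q'$. Its triangles are connected through their edges, and each of these edges has a non-pole end. By regularity, one of the following holds:

- the zone is *empty*: it meets $H$ only in the poles; or
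- the zone is *quadrangulated*: it is covered by closed 4-faces of $H$, and all its non-pole vertices from $G$ are regular in $H$.

### 5.4 Folding the zones

We modify $H$ inside each zone, keeping it plane, loopless and triangle-free. Call the result $J$. Every colouring of $J$ will give a colouring of $H$.

Let $m\in\{i+25,i+75\}$. A path of length at most 20 that starts on $C_m\cap\Omega$ and avoids the poles stays in $B_q$ and in the interior of $\Omega$. All modifications take place within this range. So they do not interact, they contract no vertex of $X$, and Lemma 9 applies to $J$.

Suppose $\Omega$ is quadrangulated. Let $P$ be the sequence of non-pole vertices of $G$ on $C_m\cap\Omega$. Consecutive vertices of $G$ on $C_m\cap\Omega$ lie on a common 4-face of $H$, where they are adjacent or opposite.

A *link* is a diagonal of a face incident with a vertex of $P$, such that neither end is a pole. Draw each link in its face. Contracting a tree of non-crossing links preserves planarity. We keep parallel edges, so the faces in $\Omega$ then have length 2 or 4.

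For $p\in P$, let $N^*(p)$ be its set of non-pole neighbours in $H$. At most one pole is adjacent to $p$, so $N^*(p)$ is connected by links. For consecutive $p,p'\in P$:

- if they are opposite, then $pp'$ is a link and $N^*(p)\cap N^*(p')\ne\emptyset$;
- if they are adjacent, then $p\in N^*(p')$ and $p'\in N^*(p)$.

This gives the following.

> **(†)** Starting in either $\{p\}$ or $N^*(p)$, we can follow $P$ by a walk of links. The walk switches between these two kinds of set exactly at the steps between adjacent vertices.

**(a) Empty zone.** With at most one pole, do nothing. With two poles, draw a new $z$–$z'$ path of length three along $C_m\cap\Omega$, and call it the *neck* of $q$.

In the remaining cases the zone is quadrangulated.

**(b) At most one pole, and $H\cap\Omega$ is bipartite.** Call its classes black and white, with the pole white. The links with black ends do not cross, and by (†) they form a connected graph. Contract a spanning tree of this graph to a vertex $x$. The zone remains bipartite, so no triangle arises.

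The black vertices of $P$ have become $x$, and the white vertices of $P$ now have $x$ as their only neighbour. So the part of the graph in $\overline{D_m}$ attaches to the rest only at $x$ and at the pole. The pole, if there is one, is adjacent to $x$.

**(c) At most one pole, and $H\cap\Omega$ is not bipartite.** The odd cycles in $\Omega$ are then exactly those that enclose $F_q$. So the number of steps between adjacent vertices around $C_m$ is odd.

By (†), there is a walk of links whose ends are joined in $H$ by a walk of length three. With no pole, it goes from some $p$ to $N^*(p)$. With a pole $z$, it goes from a neighbour of $z$ to a vertex at distance two from $z$.

Take a shortest walk of links with this property. It is a path. It does not use both diagonals of a face, since otherwise a shorter subwalk would have adjacent ends.

Contract its links one at a time. Stop just before the first contraction that would create a closed walk of length three. The ends of that link have a common neighbour and are also joined by a walk of length three. So they lie on a 5-cycle in $\Omega$. This cycle encloses $F_q$, and it passes through the pole if there is one.

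Do this for both values of $m$. We obtain nested 5-cycles $N$ (outer) and $N'$ (inner), to which Lemma 6 applies.

**(d) Two poles $z,z'$.** Here $H\cap\Omega$ is bipartite. By (†), there is a path of links from a neighbour of $z$ to a vertex joined to $z'$ by a path of length at most two in $\Omega$. Its vertices lie in one bipartition class, so its links do not cross.

Contract these links one at a time. If no triangle arises, we get a $z$–$z'$ path of length two or three. Call it the *neck*.

Any triangle that arises must use an edge $zz'$, because the zone remains bipartite. In that event, stop just before the triangle appears. As in (c) we get a 5-cycle, which now consists of $zz'$ and a path of length four in $\Omega$.

If this happens for both values of $m$, let the *neck* be the closed disc between the two paths, and say that it has length four. Lemma 6 applies to the two 5-cycles.

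### 5.5 Requests with at most one pole

Each such request $q$ now lies in a part of $J$ that attaches to the rest only along a *door*. In cases (a) and (b) the door is a clique on at most two vertices. In case (c) it is the cycle $N$.

Every colouring of the door extends to this part so that $q$ is satisfied. To see this, precolour $\partial F_q$ so as to satisfy $q$, and extend by Fact A.

- If the door is a clique, permute the colours to match it.
- In case (c), use this colouring only on and inside $N'$. Negate and shift its colours so that $\delta(N')=\delta(N)$ and the colours agree at the pole. Then fill in the region between the cycles by Lemma 6. If there is no pole, shift the inner colouring as needed.

Start with any extension of $\tau$. Recolour these parts in an order in which larger discs $D_{i+100}$ come before the discs they contain. If recolouring for $q'$ changes a vertex of $F_q$, then $B_q$ lies in the disc of $q'$, so $q'$ is treated before $q$. No vertex of $Z$ is changed.

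Hence all these requests can be satisfied at once, and their cost is 1.

### 5.6 Requests with two poles

We treat four sets separately. Three of them consist of the requests in $J$ with necks of length $\ell=2$, $3$ or $4$. The fourth consists of the requests with a local path of length three. For this last set, take $J=G$, let the poles be the hubs, and let the neck be that path.

In every case the requests are free in $J$. We show that each set has cost $O(1)\cdot M(O(|X|))$.

Different necks meet only in poles. Regard them as the edges of a plane multigraph whose vertices are the poles and $V(Z)$. Add the edges of $J$ between these vertices. A *run* is a maximal sequence of parallel necks in which consecutive necks bound an empty two-sided face. By Euler's formula there are $O(|X|)$ runs. The discs that they span have disjoint interiors.

We will divide each run, apart from $O(1)$ requests that we set aside, into $O(1)$ groups. Each group will have a *representative* request with the following property.

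> **(‡)** Every colouring of $J$ that satisfies the representative can be changed, in the interior of the disc of the run, so that it satisfies all but at most two requests of the group.

This suffices. There are $O(|X|)$ representatives, so some random colouring satisfies each with probability at least $1/M(O(|X|))$. In each run choose a group uniformly, and apply (‡) if its representative is satisfied. Conditional on this event, at most four members of the group are missed with probability more than $1/2$. Set those aside. Every other request is satisfied with probability $\Omega(1/M(O(|X|)))$.

**Blocks and connectors.** Let $q_1,\dots,q_t$ be a run with poles $z,z'$. The ball of $q_h$ joins its anchor to its neck and avoids all other necks. So $F_{q_h}$ lies between necks $h-1$ and $h+1$. Set aside the first four and last four requests. Treat each residue class $h\equiv r\pmod4$ separately.

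For $g\equiv r+2\pmod 4$, define a *connector* as follows. If $\ell\le3$, it is the disc between necks $g-1$ and $g+1$. If $\ell=4$, it is neck $g$ itself.

The discs between consecutive connectors are *blocks*. Each block contains the face of one request with $h\equiv r$. A colouring of the block is *good* if it satisfies that request.

Blocks and connectors have two sides, each a $z$–$z'$ path of length $\ell$. The *value* of a side is its $\delta$.

**Case $\ell\le3$.** Colourings of the two sides of a connector extend across it if they agree at the poles and have equal values. This follows from Fact A, since the middle neck excludes chords.

There are two possible patterns on the poles: equal colours and different colours. Group the blocks by the set of patterns that occur in their good colourings, and choose any representative. Let $\varphi$ satisfy it. Then every block of the group has a good colouring that agrees with $\varphi$ at the poles.

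If $\ell=2$ or $\varphi(z)\ne\varphi(z')$, the colours of the poles determine the value of every side. Insert the good colourings and refill the connectors.

Otherwise $\ell=3$ and each value is $\pm3$. The value determines the colouring of the side. Exchanging the two colours other than $\varphi(z)$ negates all values.

Fix a good colouring for each block of the group. Call the block *discordant* if the product of its two values in that colouring differs from their product in $\varphi$. If the number of discordant blocks is odd, drop one of them.

Now proceed along the run. Use the good colourings on the remaining blocks of the group, and use $\varphi$ on all other pieces. Exchange the two colours on a piece whenever this is needed to match the previous piece. An even number of discordant blocks is used, so the last side agrees with $\varphi$. This proves (‡).

**Case $\ell=4$.** Here $zz'$ is an edge. Normalise the colours so that $\delta(z,z')=1$. Each side then has value $-2$ or $4$, and the two sides of a connector have the same value.

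Value 4 determines the colouring of a side. Value $-2$ means that $zz'$ is not the minority edge of the corresponding 5-cycle. So by Lemma 6, any two side colourings of value $-2$ extend across a connector.

Every block has a good colouring with values $(-2,-2)$. To see this, take the block alone. Outside each side, add a vertex adjacent to $z$, to $z'$ and to the middle vertex of that side. The resulting graph is triangle-free and has an outer 4-cycle. By Lemma 9, the colouring of this cycle extends to a good colouring. The new 4-faces force both values to be $-2$.

The first group consists of the blocks that also have a good colouring with values $(4,4)$. Take any colouring $\varphi$. Between its first and last connectors of value $-2$, if there are any, use good colourings with values $(-2,-2)$. On the other blocks of the group that have values $(4,4)$, use good colourings with those values. At most two blocks are missed, so (‡) holds.

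For every remaining block, each good colouring has value $-2$ on at least one side. Call a connector *early* if the part of the run from it to the last connector has a colouring with value $-2$ on it and value 4 on the last connector. The early connectors form an initial segment, because values $(-2,-2)$ are always available.

Form one group from the remaining blocks with both connectors early, and one from those with neither connector early. At most one block is left over; set it aside. In each group, let the first request be the representative.

If $\varphi$ satisfies the representative, then one of its two connectors has value $-2$. From that connector, use good colourings with values $(-2,-2)$ through the last block of the group. It remains to reach the last connector with the value that $\varphi$ gives it.

- If that value is $-2$, continue in the same way.
- If it is 4, then $\varphi$ shows that our starting connector is early. So all connectors of the group are early, and we can continue to value 4.

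This proves (‡) in all cases. It completes the proof of $(*)$ and of Proposition 8, and hence of Theorems 1 and 2. ∎
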